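\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\ep}{\varepsilon}
\newcommand{\ue}{u_\ep}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\bO}{\overline\Omega}
\newcommand{\logeps}{{|\!\log\ep|}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[Reconnection of vortex filaments]
{Reconnection of vortex filaments for the weakly damped Gross-Pitaevskii equation}
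\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Filament models of superfluids rely on a rule, due to Feynman and Schwarz, by which a vortex line reconnects when it runs into a wall or into another line. We derive this rule from the Gross-Pitaevskii equation with damping of order $1/\logeps$, as the core size $\ep$ tends to zero, for collisions with a wall and for mirror symmetric collisions of two filaments. For all well-prepared data, a filament of arbitrary shape moves by binormal curvature with friction until the time $t_*$ of contact. It then neither bounces nor passes through. It is cut open, and both the gap between its ends and the length it has lost are at least $c\sqrt{t-t_*}$.
\end{abstract}

\maketitle

\section{Introduction}

To leading order a thin vortex filament is driven by its own curvature, and curves that move in this way cross one another, and the walls of their container, without noticing. Quantized vortices are believed to behave differently. Feynman \cite{Fe} suggested that they break and rejoin when they meet, and Schwarz \cite{Sch} built on this idea the standard model of superfluid turbulence. In its simplest form, a filament with unit tangent $\tau$ and curvature vector $\kappa$ has velocity
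\begin{equation}\label{law}
V=\frac{\alpha\kappa-\tau\times\kappa}{1+\alpha^2},
\qquad\mbox{that is,}\qquad \alpha V+\tau\times V=\kappa,
\end{equation}
where $\alpha>0$ measures friction. At each collision with a wall or another filament, it is cut and reconnected by hand. The rule is supported by simulations \cite{KL, VPK} and experiments \cite{BPSL}, in which the reconnected strands separate like the square root of time.

Rigorous derivations of filament dynamics from the Gross-Pitaevskii equation stop before this event. Jerrard and Smets \cite{JS21} obtained the Klein-Majda-Damodaran system for nearly parallel filaments as long as these stay apart, and they pointed out that reconnection should invalidate the conclusion afterwards. Del Pino, Juneman, Musso and Wei \cite{DJMW} recently constructed solutions that follow any smooth closed binormal flow as long as it stays embedded.

\smallskip

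In this paper we go past the collision. We study
\begin{equation}\label{gp}
(\alpha+i\logeps)\,\partial_t\ue=\Delta\ue+\frac1{\ep^2}(1-|\ue|^2)\ue\ \mbox{ in }\Omega,
\qquad \partial_\nu\ue=0\ \mbox{ on }\partial\Omega,
\end{equation}
where $\alpha>0$ is fixed and may be arbitrarily small. This is the Gross-Pitaevskii equation, on the time scale of the binormal flow, with a phenomenological damping \cite{Pi} of relative size $\alpha/\logeps$. The domain $\Omega$ is a bounded connected open subset of $M$, where $M$ is $\R^3$ or its quotient by a discrete group of translations. Its boundary, the \emph{wall}, is smooth and has outer unit normal $\nu$. The periodic cylinders of \cite{JS21} are examples. For data $\ue^0\in H^1(\Omega,\C)$, the parabolic equation \eqref{gp} has a unique global solution, continuous in $H^1$ and smooth for $t>0$.

\subsection{Statement of main result}

The energy and the vorticity of a function $u=u^1+iu^2$ are
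\[
E_\ep(u):=\int_\Omega e_\ep(u),\quad e_\ep(u):=\frac12|\nabla u|^2+\frac{(1-|u|^2)^2}{4\ep^2},
\qquad Ju:=\nabla u^1\times\nabla u^2 .
\]
For a finite vector measure $J$ on $\Omega$ we set
\[
\gap(J):=\sup\Big\{\int_\Omega\nabla\phi\cdot dJ\ :\ \phi\in C^1(\bO),\ \|\phi\|_\infty\le1,\ \|\nabla\phi\|_\infty\le1\Big\}.
\]
This vanishes for a union of closed curves. For an arc with two nearby ends it is the distance in $\bO$ between them, and for several arcs with nearby ends it is the length of a minimal connection.

Let $\gamma(\cdot,t)$, $t\in[0,T]$, be a smooth family of embeddings into $M$ of finitely many copies of $\R/\Z$, such that $\partial_t\gamma=V$ is given by \eqref{law}. We write $\Gamma_t$ for the image, $|\Gamma_t|$ for its length, and $[\Gamma_t]:=\tau\,\calH^1|_{\Gamma_t}$. We assume that these curves hit the wall at some $t_*\in(0,T)$:
\begin{equation}\label{hit}
\begin{gathered}
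\Gamma_t\subset\Omega\ \mbox{ for }0\le t<t_*,\qquad
\Gamma_{t_*}\cap\partial\Omega\ \mbox{ is finite and nonempty},\\
V\cdot\nu>0\ \mbox{ on }\Gamma_{t_*}\cap\partial\Omega .
\end{gathered}
\end{equation}
Note that $V\cdot\nu\ge0$ holds at any first contact.

\begin{theorem}\label{T.main}
Assume \eqref{hit}. There exist $c,\delta>0$, depending only on $\Omega$, $\alpha$ and $\gamma$, with the following property. Let $\ue$ solve \eqref{gp}, with data such that
\begin{equation}\label{data}
J\ue^0\to\pi[\Gamma_0]\ \mbox{ in }\mathcal D'(\Omega),
\qquad \frac{E_\ep(\ue^0)}{\pi\logeps}\to|\Gamma_0|
\end{equation}
as $\ep\to0$. Then for every $t\in[0,t_*]$,
\begin{equation}\label{before}
J\ue(t)\to\pi[\Gamma_t]\ \mbox{ in }\mathcal D'(\Omega),
\qquad \frac{e_\ep(\ue(t))}{\pi\logeps}\rightharpoonup\calH^1|_{\Gamma_t}\ \mbox{ on }\bO .
\end{equation}
For every $t\in(t_*,t_*+\delta)$,
\begin{equation}\label{loss}
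\limsup_{\ep\to0}\frac{E_\ep(\ue(t))}{\pi\logeps}\le|\Gamma_{t_*}|-c\sqrt{t-t_*},
\end{equation}
and every limit point $J_t$ of $J\ue(t)/\pi$ satisfies
\begin{equation}\label{open}
|J_t|(\Omega)\le|\Gamma_{t_*}|-c\sqrt{t-t_*},
\qquad \gap(J_t)\ge c\sqrt{t-t_*}.
\end{equation}
Finally, the gap is already present before passing to the limit:
\begin{equation}\label{open.ep}
\Big|\Big\{t\in(t_*,t_*+\delta):\ \gap\big(J\ue(t)/\pi\big)<c\sqrt{t-t_*}\Big\}\Big|\to0 .
\end{equation}
\end{theorem}

A flat wall acts as a mirror, so the theorem also describes collisions of two filaments in the absence of any boundary. Let $M=\R^3/\Z^3$ and $\Omega=\{0<x_3<\frac12\}$. Let $\Gamma_t'$ be the reflection of $\Gamma_t$ in $\{x_3=0\}$, with its orientation reversed.

\begin{corollary}\label{C.two}
Assume \eqref{hit}. Let $\ue$ solve the equation in \eqref{gp} on the whole torus, with data that are even in $x_3$ and satisfy \eqref{data} in $\Omega$. Then $J\ue(t)\to\pi([\Gamma_t]+[\Gamma_t'])$ for $t\le t_*$. For $t\in(t_*,t_*+\delta)$, every limit point $J_t$ of $J\ue(t)/\pi$ is divergence free on $M$ and satisfies
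\[
|J_t|(M)\le2|\Gamma_{t_*}|-2c\sqrt{t-t_*},\qquad \gap(J_t|_\Omega)\ge c\sqrt{t-t_*}.
\]
Thus the two filaments have merged: vortex lines now run from one half of the torus into the other.
\end{corollary}

Indeed, $\ue$ remains even by uniqueness, so its restriction to $\Omega$ solves \eqref{gp}, and limits of the vorticity are dominated by those of the energy (Proposition \ref{P.comp}).

The simplest example is the oblique collision of two equal rings. Under \eqref{law} a circle of radius $R$ sweeps out a cone of height $R/\alpha$. For a small circle in $\Omega$, \eqref{hit} holds as soon as the apex of this cone lies beyond the mirror and its axis is not vertical.

\medskip

\noindent{\bf Comments.}
The second inequality in \eqref{open} excludes that the filament bounces off the wall or slides along it as a closed curve. The first excludes that the two filaments of Corollary \ref{C.two} pass through each other, as the smooth solution of \eqref{law} does, because $|\Gamma_t|=|\Gamma_{t_*}|-O(t-t_*)$. The approach is linear in time, while the separation has infinite initial speed and comes with a burst of dissipation. The filament itself survives, since $J_t\to[\Gamma_{t_*}]$ as $t\downarrow t_*$ by Proposition \ref{P.comp}.

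The mechanism is as follows. Because of the Neumann condition, the force exerted by the wall is exactly $e_\ep(\ue)\nu$, see \eqref{stress}. So the wall pulls and never pushes, and it cannot stop an incoming filament. The filament must therefore acquire ends. Each end is a two-dimensional vortex of the trace of $\ue$, so it carries a wall energy of order $\logeps$, and it is pulled with a force comparable to the full line tension. A curve that grazes the wall cannot balance this force. It has to turn by a definite angle, and moving it into such a position dissipates the energy in \eqref{loss}.

To our knowledge this is the first proof of reconnection in the small core limit of a Gross-Pitaevskii equation. For fixed $\ep$ and without damping, Enciso and Peralta-Salas \cite{EP} constructed particular solutions whose zero sets undergo prescribed reconnections, in a region where the solution is small and nearly linear. Here the event is macroscopic, and it is forced for all data satisfying \eqref{data}. In two dimensions, the motion law in the present damping regime is due to Kurzke, Melcher, Moser and Spirn \cite{KMMS} and to Miot \cite{Mi}, and collisions for the heat flow were analyzed in \cite{BOS05, Se}. In higher dimensions the heat flow converges to a Brakke flow for all times \cite{BOS06}, a notion that allows filaments to cross. We know of no reference for \eqref{before}, and we prove it along the way.

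Several tools come from earlier work. Comparing length with the flux of a field that extends $\tau$ is the idea behind the stability theorem of \cite{JS15}; see also \cite{Je}, and \cite{FLS} for a parabolic counterpart. We use a weighted version in which the field is locally a gradient. Proposition \ref{P.prod} extends up to the wall the product estimate of Sandier and Serfaty \cite{SS}, which rests on the Jacobian estimate of Jerrard and Soner \cite{JSo}. Normal variations were used to bound the wall energy of the Allen-Cahn equation in \cite{MT}, and boundary monotonicity for the Neumann problem appears in \cite{Ch}.

We do not treat the case $\alpha=0$. The proof needs the $L^2$ bound on $\partial_t\ue$ that damping provides, and our constants degenerate as $\alpha\to0$. Nor do we treat collisions of two filaments without mirror symmetry. Finally, we do not show that the continuation is unique, or that the exponent $\frac12$ is optimal.

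\medskip

The rest of this introduction states the intermediate results and deduces Theorem \ref{T.main} from them. Those that involve the curves $\Gamma_t$ are proved in Section \ref{S.dyn}. The others hold for all solutions with energy $O(\logeps)$, and are proved in Sections \ref{S.jac} and \ref{S.comp}.

\subsection{Further notation}

We write $\ell:=\logeps$, and often $u$ and $e$ for $\ue$ and $e_\ep(\ue)$. For complex numbers, $z\cdot z':=\operatorname{Re}(z\overline{z'})$. Time is the coordinate with index $0$, and vectors of $\R^3$ are viewed as vectors of $\R^4$ with no time component. For $a\in\R^4$ and $\xi=(\xi_0,\xi')\in\C\times\C^3$, let $\partial_a:=\sum a_j\partial_j$ and $\xi_a:=\sum a_j\xi_j$. We set $J(\xi):=\operatorname{Re}\xi'\times\operatorname{Im}\xi'$, so that
\[
J(\xi)\cdot(a\times b)=i\xi_a\cdot\xi_b\quad\mbox{for }a,b\in\R^3,
\qquad |J(\xi)|\le\tfrac12|\xi'|^2 .
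\]

Let $f:=(\alpha+i\ell)\partial_tu$ and $S_{jk}:=e\,\delta_{jk}-\partial_ju\cdot\partial_ku$ for $1\le j,k\le3$. Integration by parts gives the balance laws
\begin{align}
\frac d{dt}\int_\Omega\phi\,e&=\int_\Omega\partial_t\phi\,e-\partial_tu\cdot\partial_{\nabla\phi}u-\alpha\phi|\partial_tu|^2,\label{energy}\\
\int_{\partial\Omega}e\,Z\cdot\nu&=\int_\Omega S:\nabla Z-f\cdot\partial_Zu,\label{stress}\\
\frac d{dt}\int_\Omega X\cdot Ju&=\int_\Omega\partial_tX\cdot Ju+i\partial_tu\cdot\partial_{\curl X}u.\label{vort}
\end{align}
Here $\phi$ and $Z$ are arbitrary Lipschitz test functions, and $X$ is smooth with compact support in $\Omega$. Since $\dv Ju=0$, we also have
\begin{equation}\label{stokes}
\int_\Omega\nabla\phi\cdot Ju=\int_{\partial\Omega}\phi\,Ju\cdot\nu ,
\end{equation}
and $Ju\cdot\nu$ is the two-dimensional Jacobian of the trace $v:=u|_{\partial\Omega}$. We set
\[
N_\ep(t):=\gap\big(J\ue(t)/\pi\big).
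\]

From now on $\ue$ solves \eqref{gp} with $E_\ep(\ue^0)\le C_0\ell$. Under \eqref{data} we take $C_0=\pi|\Gamma_0|+1$. Constants $c,C$ may depend on $\Omega,\alpha,T,C_0$ and $\gamma$. With $K(t):=\ell+\|f(t)\|_{L^2}^2$, the choice $\phi=1$ in \eqref{energy} yields
\begin{equation}\label{apriori}
E_\ep(u(t))\le C\ell,\qquad\int_0^\infty\|\partial_tu\|_{L^2}^2\,dt\le C\ell,\qquad\int_0^{2T}K\,dt\le C\ell^3 .
\end{equation}
A smooth extension $Z$ of $\nu$ in \eqref{stress} yields
\begin{equation}\label{wall}
\int_{\partial\Omega}e(t)\le CK(t).
\end{equation}
We call $t\in(0,T]$ a \emph{good time}, and write $t\in\calG_\ep$, if $\int_{\partial\Omega}e(t)\le\ell^5$. Then
\begin{equation}\label{bad}
|[0,T]\setminus\calG_\ep|\le C\ell^{-2}.
\end{equation}

\subsection{Jacobian estimates up to the wall}

We shall use \eqref{stress} with fields that are not tangent to the wall. The term $f\cdot\partial_Zu$ contains $\ell\, i\partial_tu\cdot\partial_Zu$, for which the Cauchy-Schwarz inequality loses a factor $\ell$. The estimates of \cite{JSo, SS} recover this factor for compactly supported test functions, but for general maps they fail up to the boundary. We show that they do hold for solutions of \eqref{gp}.

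\begin{proposition}\label{P.prod}
Fix $m\ge1$ and $a,b\in\R^4$. Then
\begin{equation}\label{prod}
\Big|\int_I\!\int_\Omega\phi\ i\partial_au\cdot\partial_bu\Big|
\le\frac1{2\ell}\int_I\!\int_\Omega\phi\,\big(|\partial_au|^2+|\partial_bu|^2\big)+o(1),
\end{equation}
uniformly over intervals $I\subset[0,T]$ and functions $\phi:I\times\bO\to[0,1]$ with $\Lip\phi\le\ell^m$. If $a,b\in\R^3$, the same inequality holds without the time integrals, uniformly over good times.
\end{proposition}

Let $Z_\ep$ be uniformly bounded spatial vector fields with space-time Lipschitz constants at most $\ell^m$, and fix $\sigma>0$. We apply \eqref{prod} to the positive and negative parts of the components of $Z_\ep$, with $\partial_a=\sigma^{1/2}\partial_t$ and $\partial_b=\sigma^{-1/2}\partial_j$. This gives
\begin{equation}\label{force}
\frac1\ell\Big|\int_I\!\int_\Omega f\cdot\partial_{Z_\ep}u\Big|
\le\frac C\ell\int_I\!\int_\Omega|Z_\ep|\Big(\sigma|\partial_tu|^2+\frac1\sigma|\nabla u|^2\Big)+o(1).
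\end{equation}

The sharp constant in \eqref{prod} reduces integral inequalities to linear algebra. To a quadratic form $q(\xi)=\sum A_{jk}\,\xi_j\cdot\xi_k+A'_{jk}\,i\xi_j\cdot\xi_k$ on $\C^4$, with $A$ real symmetric and $A'$ real antisymmetric, we associate the density
\[
q[u]:=\sum_{j,k=0}^3\frac1\ell A_{jk}\,\partial_ju\cdot\partial_ku+A'_{jk}\,i\partial_ju\cdot\partial_ku .
\]

\begin{proposition}\label{P.form}
Let $I\subset[0,T]$ be a compact interval. Let $q$ have coefficients $A\in C^0(I\times\bO)$ and $A'\in C^1(I\times\bO)$, and assume that $q\ge0$ at every point. Then
\[
\int_I\!\int_\Omega q[u]\ge-o(1).
\]
If $q$ does not involve $\xi_0$, then also $\int_\Omega q[u](t)\ge-o(1)$, uniformly for $t\in I\cap\calG_\ep$. Moreover,
\begin{equation}\label{Nbound}
N_\ep\le C\ \mbox{ on }\calG_\ep,\qquad\int_{[0,T]\setminus\calG_\ep}N_\ep\,dt\to0 .
\end{equation}
\end{proposition}

\subsection{Compactness in time}

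\begin{proposition}\label{P.comp}
Every sequence $\ep\to0$ has a subsequence along which, for every $t\in[0,T]$,
\[
\frac{e(t)}{\pi\ell}\rightharpoonup\mu_t\ \mbox{ as measures on }\bO,
\qquad\frac{Ju(t)}\pi\to J_t\ \mbox{ in }\mathcal D'(\Omega).
\]
Each $J_t$ is an integer multiplicity rectifiable current without boundary in $\Omega$, and $|J_t|\le\mu_t$. For $X\in C_c^\infty(\Omega,\R^3)$,
\begin{gather}
\sup_{t\in[0,T]}\Big|\int_\Omega X\cdot Ju(t)\Big|\le C\|X\|_\infty+o(1)\|X\|_{C^1},\label{Jbound}\\
\Big|\int_\Omega X\cdot d(J_t-J_s)\Big|\le C\|\nabla X\|_\infty|t-s|^{1/2}.\label{holder}
\end{gather}
\end{proposition}

\subsection{Proof of the main theorem}

We now assume \eqref{hit} and \eqref{data}. It suffices to prove the conclusions along a sequence as in Proposition \ref{P.comp}, with constants that do not depend on it, and we fix such a sequence. The length lost after contact is
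\begin{equation}\label{D}
D(t):=\mu_{t_*}(\bO)-\mu_t(\bO)=\lim_{\ep\to0}\frac\alpha{\pi\ell}\int_{t_*}^t\!\int_\Omega|\partial_tu|^2 .
\end{equation}

The proof rests on three lemmas. The first is a stability estimate, in which the wall enters only through the gap.

\begin{lemma}\label{L.rel}
Let $I=[t_0,t_1]$, where either $0=t_0<t_1<t_*$, or $t_0=t_*$ and $t_1-t_*>0$ is small enough. There exist smooth functions $w>0$, $g$ and smooth vector fields $Y$, $B$ on $I\times\bO$, independent of $\ue$, such that
\begin{equation}\label{calib}
Y=w\tau\mbox{ on }\Gamma_t,\qquad|Y|<w\mbox{ off }\Gamma_t,\qquad Y=\nabla g\mbox{ near }I\times\partial\Omega,
\end{equation}
and such that the quantities
\begin{gather*}
F(t):=\int_{\bO}w\,d\mu_t-\int_\Omega(Y-\nabla g)\cdot dJ_t,\\
\Phi(t):=\limsup_{\ep\to0}\frac1\ell\int_{t_0}^t\!\int_\Omega|\partial_tu+\partial_Bu|^2,
\qquad\calN(t):=\limsup_{\ep\to0}\int_{t_0}^tN_\ep\,ds
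\end{gather*}
satisfy, for all $t\in I$ and with constants depending also on $I$,
\begin{equation}\label{rel}
F(t)+c\,\Phi(t)\le F(t_0)+C\int_{t_0}^tF\,ds+C\calN(t).
\end{equation}
In the first case $g=0$ and the last term can be omitted.
\end{lemma}

We fix one interval $[t_*,t_1]$ of the second kind. In the next two lemmas, $F$, $\Phi$ and $\calN$ refer to it. They say that the filament cannot stay closed, and that it cannot have ends for long without dissipating energy.

\begin{lemma}\label{L.bounce}
If $s\in(t_*,t_1]$ and $F\le0$ on $[t_*,s]$, then $\calN(s)>0$.
\end{lemma}

\begin{lemma}\label{L.ends}
There exist $c_0,\rho_0,C>0$ with the following property. Let $0<\rho\le\rho_0$ and assume that $D(t_*+\rho^2)\le c_0\rho$. Then for all $s\in(t_*,t_*+\rho^2]$ and all $\beta>0$,
\[
\limsup_{\ep\to0}\big|\{t\in(t_*,s):N_\ep(t)>\beta\}\big|\le C\rho\,\Phi(s).
\]
\end{lemma}

The proofs of Lemmas \ref{L.bounce} and \ref{L.ends} use \eqref{before}, which the first step below derives from Lemma \ref{L.rel} alone.

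\begin{proof}[{\bf Proof of Theorem \ref{T.main}}]
{\bf 1}. \emph{Before contact.} Apply Lemma \ref{L.rel} on an interval of the first kind. Since $g=0$ and $|J_t|\le\mu_t$, we have $F\ge0$. By \eqref{data}, $J_0=[\Gamma_0]$ and $\mu_0=|J_0|$, so $F(0)=0$. Gr\"onwall's inequality gives $F=0$. Hence $\mu_t$ is carried by $\Gamma_t$, and $J_t=\tau\mu_t$. As $J_t$ has no boundary, its multiplicity is constant on each component of $\Gamma_t$. It is an integer and is continuous in $t$ by \eqref{holder}, so it equals $1$. This proves \eqref{before} for $t<t_*$.

By \eqref{holder} again, $J_{t_*}=[\Gamma_{t_*}]$ in $\Omega$. The contact set is finite, so $\mu_{t_*}\ge\calH^1|_{\Gamma_{t_*}}$. Since the energy is nonincreasing, equality holds. This proves \eqref{before} for $t=t_*$.

\smallskip

{\bf 2}. \emph{The functional $F$ detects the gap.} From now on we work on $[t_*,t_1]$. Since $\Gamma_{t_*}$ is closed, Step 1 gives $F(t_*)=0$. Let
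\begin{equation}\label{Fep}
F_\ep(t):=\frac1\pi\int_\Omega\frac{w\,e}\ell-(Y-\nabla g)\cdot Ju .
\end{equation}
By Proposition \ref{P.comp}, $F_\ep\to F$ pointwise and boundedly. Let $C_1:=1+\|g\|_{C^1}$. Because $|Y|\le w$, the bound $|J_t|\le\mu_t$ and Proposition \ref{P.form} give, respectively,
\begin{equation}\label{detect}
C_1\gap(J_t)\ge-F(t),\qquad C_1N_\ep(t)\ge-F_\ep(t)-o(1)\ \mbox{ for }t\in\calG_\ep .
\end{equation}
We also note, from \eqref{apriori} and \eqref{D}, that
\begin{equation}\label{DPhi}
\Phi(t)\le C\big(D(t)+t-t_*\big),\qquad D(t)\le C\big(\Phi(t)+t-t_*\big).
\end{equation}

\smallskip

{\bf 3}. \emph{Loss of length.} Let $c_1\in(0,c_0]$ and $\rho\in(0,\rho_0]$ be small, set $t=t_*+\rho^2$, and suppose that $D(t)\le c_1\rho$. Lemma \ref{L.ends} and \eqref{Nbound}, with $\beta\to0$, show that $\calN(s)\le C\rho\,\Phi(s)$ for $s\in(t_*,t]$. For small $\rho$ this term is absorbed in \eqref{rel}, and
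\[
F(s)+\frac c2\,\Phi(s)\le C\int_{t_*}^sF .
\]
By Gr\"onwall's inequality the right-hand side is nonpositive, so $F\le-\frac c2\Phi$ on $(t_*,t]$. Lemma \ref{L.bounce} now gives $\calN(s)>0$. Hence $\Phi(s)>0$, and $F(s)<0$, for every $s\in(t_*,t]$.

By \eqref{detect} and \eqref{bad}, $N_\ep>\beta$ on the set $\{F<-2C_1\beta\}$, except on a subset of measure $o(1)$. We apply Lemma \ref{L.ends} once more, let $\beta\to0$, and use \eqref{DPhi}:
\[
\rho^2=\big|\{s\in(t_*,t):F(s)<0\}\big|\le C\rho\,\Phi(t)\le C(c_1+\rho)\rho^2 .
\]
This is impossible if $c_1$ and $\rho$ are small. Therefore $D(t)>c_1\sqrt{t-t_*}$ on some interval $(t_*,t_*+\delta)$. This proves \eqref{loss} and the first part of \eqref{open}.

\smallskip

{\bf 4}. \emph{The gap.} The function $F$ is bounded, and $\calN(t)\le C(t-t_*)$ by \eqref{Nbound}. So \eqref{rel}, \eqref{DPhi} and Step 3 yield
\[
-F(t)\ge c\,\Phi(t)-C(t-t_*)\ge c'\sqrt{t-t_*}
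\]
after decreasing $\delta$. Together with \eqref{detect} and \eqref{bad}, this gives the second part of \eqref{open} and \eqref{open.ep}, for any constant smaller than $c'/C_1$.
\end{proof}

\section{Dynamics}\label{S.dyn}

In this section we prove Lemmas \ref{L.rel}, \ref{L.bounce} and \ref{L.ends}. For $x$ in a tubular neighbourhood of $\Gamma_t$ in $M$, let $\theta(x,t)$ be the parameter of the nearest point of $\Gamma_t$, and let $z:=x-\gamma(\theta,t)$. We extend $\tau$, $\kappa$ and $V$ to the tube by evaluating them at $\theta$. Differentiating $z\cdot\tau=0$ gives
\begin{equation}\label{w0}
\nabla\theta=w_0\tau,\qquad w_0:=\frac1{|\partial_\theta\gamma|\,(1-\kappa\cdot z)} .
\end{equation}

\begin{proof}[Proof of Lemma \ref{L.rel}]
{\bf 1}. \emph{The fields.} For small $r>0$, let $\chi$ be a smooth cutoff equal to $1$ for $|z|\le2r$ and to $0$ for $|z|\ge3r$. Let $\chi_1$ be a smooth cutoff equal to $1$ for $|z|\le r$ and to $0$ for $|z|\ge2r$. Let $\mathcal A$ be the set of points of $\partial\Omega$ that are within distance $3r$ of $\Gamma_t$ for some $t\in I$.

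In the first case we choose $r$ so that $\mathcal A$ is empty, and set $\zeta=0$. In the second case we fix disjoint balls around the contact points in which, for $t$ near $t_*$, $\theta$ has a smooth real-valued determination and $V\cdot\nu>0$ on the wall. If $r$ and $t_1-t_*$ are small, these balls contain $\mathcal A$. We choose a smooth $\zeta$ supported in them and equal to $1$ near $\mathcal A$. In both cases we define
\begin{gather*}
g:=\zeta\chi\theta,\qquad Y:=\chi\nabla\theta+\zeta\theta\nabla\chi,\qquad B:=\chi V,\\
w:=\chi_1w_0(1+|z|^2)+(1-\chi_1)(1+\|Y\|_\infty),\qquad Z:=wB .
\end{gather*}
Then $Y-\nabla g=\chi\big((1-\zeta)\nabla\theta-\theta\nabla\zeta\big)$ vanishes near the wall, \eqref{calib} holds, and $Z\cdot\nu\ge0$ on $\partial\Omega$.

\smallskip

{\bf 2}. \emph{The derivative.} We differentiate the function $F_\ep$ of \eqref{Fep} using \eqref{energy} and \eqref{vort}, and we add \eqref{stress} divided by $\ell$. With $P:=(1-|u|^2)^2/(4\ep^2)$, the result is
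\begin{equation}\label{dF}
\pi F_\ep'=\int_\Omega\Big(q[u]+(\partial_tw+\dv Z)\frac P\ell+\nabla\partial_tg\cdot Ju\Big)-\frac1\ell\int_{\partial\Omega}e\,Z\cdot\nu,
\end{equation}
where
\begin{align*}
q(\xi):={}&-\alpha w|\xi_0|^2-\xi_0\cdot\xi_{\nabla w}-(\alpha+i)\xi_0\cdot\xi_Z-i\xi_0\cdot\xi_{\curl Y}\\
&+\tfrac12(\partial_tw+\dv Z)|\xi'|^2-\sum_{k=1}^3\xi_k\cdot\xi_{\partial_kZ}-\partial_tY\cdot J(\xi).
\end{align*}
The wall term in \eqref{dF} is nonpositive. We claim that
\begin{equation}\label{alg}
q(\xi)+\frac{\alpha w}2|\xi_0+\xi_B|^2\le C\calE(\xi),
\qquad\calE(\xi):=\frac w2|\xi'|^2-Y\cdot J(\xi)\ge0 .
\end{equation}
Assume this for the moment, and enlarge $C$ so that $\partial_tw+\dv Z\le Cw$. We have
\[
\int_\Omega\calE[u]+\frac{wP}\ell=\pi F_\ep-\int_\Omega\nabla g\cdot Ju ,
\]
and both integrals involving $g$ are bounded by $C\|g\|_{C^2}N_\ep$. We integrate \eqref{dF} over $[t_0,t]$, apply Proposition \ref{P.form} to the difference of the two sides of \eqref{alg}, and let $\ep\to0$. This gives \eqref{rel}.

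\smallskip

{\bf 3}. \emph{Proof of \eqref{alg}.} Since $Z=wB$, completing the square gives
\[
q=-\alpha w|\xi_0+\xi_B|^2-(\xi_0+\xi_B)\cdot R+q_1,
\]
where
\begin{align*}
R&:=\xi_{\nabla w}-(\alpha+i)\xi_Z-i\xi_{\curl Y},\\
q_1&:=\tfrac12(\partial_tw+\dv Z)|\xi'|^2-w\sum_{k=1}^3\xi_k\cdot\xi_{\partial_kB}-\partial_tY\cdot J(\xi)+i\xi_B\cdot\xi_{\curl Y}.
\end{align*}
It suffices to show that $|R|^2+|q_1|\le C\calE$. At distance at least $r$ from $\Gamma_t$ this is clear, because there $\calE\ge c|\xi'|^2$.

For $|z|<r$ we have $Y=\nabla\theta$, $\curl Y=0$, $B=V$ and $w=w_0(1+|z|^2)$. If $(n_1,n_2,\tau)$ is a positive orthonormal frame, then
\[
\calE=\frac{w_0}2\Big(|\xi_\tau|^2+|\xi_{n_2}-i\xi_{n_1}|^2+|z|^2|\xi'|^2\Big).
\]
Consequently, for bounded $a\in\R^3$,
\begin{equation}\label{conf}
|\xi_\tau|+|z|\,|\xi'|+|i\xi_a-\xi_{\tau\times a}|\le C\sqrt\calE .
\end{equation}
Thus $R=\xi_a+O(\sqrt\calE)$ with $a=\nabla w-w(\alpha V+\tau\times V)$. On $\Gamma_t$ the normal part of $\nabla w$ is $w\kappa$ by \eqref{w0}, so $a$ is tangent there by \eqref{law}. Hence $a=(a\cdot\tau)\tau+O(|z|)$, and $|R|\le C\sqrt\calE$.

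For $q_1$, let $b:=w_0\partial_\theta V$, so that $\partial_kB=\tau_kb$. From $V\cdot\tau=0$ and \eqref{w0},
\[
\dv V=\tau\cdot b=-\frac{\kappa\cdot V}{1-\kappa\cdot z}=-\frac{V\cdot\nabla w_0}{w_0},
\]
so $\dv(w_0V)=0$. Also $(\partial_t+V\cdot\nabla)|z|^2=0$. Therefore $\partial_tw+\dv Z=(1+|z|^2)\partial_tw_0$. Let $n:=\partial_t\tau$, the derivative being taken at fixed $x$. Then $\partial_tY=\partial_tw_0\,\tau+w_0n$, and
\[
q_1=\frac{\partial_tw_0}{w_0}\,\calE-w\,\xi_\tau\cdot\xi_b-w_0\,n\cdot J(\xi).
\]
Since $n=(\tau\times n)\times\tau$, \eqref{conf} gives
\[
n\cdot J(\xi)=i\xi_{\tau\times n}\cdot\xi_\tau=-\xi_n\cdot\xi_\tau+O(\calE).
\]
So $q_1=-w_0\,\xi_\tau\cdot\xi_{b-n}+O(\calE)$. On $\Gamma_t$ we have $\partial_t\theta=0$, because $\partial_t\gamma$ is normal. Hence $n=\partial_t(\partial_\theta\gamma/|\partial_\theta\gamma|)$ there, which is the normal part of $b$. It follows that $b-n=(b\cdot\tau)\tau+O(|z|)$, and $|q_1|\le C\calE$ by \eqref{conf}.
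\end{proof}

\begin{proof}[Proof of Lemma \ref{L.bounce}]
Suppose that $\calN(s)=0$. Then
\[
\lim_{\ep\to0}\frac1\pi\int_{t_*}^s\!\int_\Omega\frac{w\,e}\ell-Y\cdot Ju=\int_{t_*}^sF\le0 .
\]
Proposition \ref{P.form}, applied to $\frac12|Y||\xi'|^2-Y\cdot J(\xi)$, shows that the left-hand side is at least $\int_{t_*}^s\int(w-|Y|)\,d\mu_t\,dt$. So $\mu_t$ is carried by $\Gamma_t\cap\bO$ for almost every $t\in(t_*,s)$.

Consider a component that touches the wall, say at $\gamma(\theta_*,t_*)$. Choose $\psi_1\in C^\infty(\R/\Z)$ with integral $1$, supported away from the contact parameters. Choose a cutoff $\tilde\chi$, equal to $1$ near this component, and supported in so thin a tube that $X:=\tilde\chi\,\psi_1(\theta)\nabla\theta$ has compact support in $\Omega$ for $t$ near $t_*$. By \eqref{before} and \eqref{holder}, $\int X\cdot dJ_t\to1$ as $t\downarrow t_*$.

Since $V\cdot\nu>0$ at the contact point, we can find an interval $I'\subset(t_*,s)$ of positive length and a neighbourhood $\Theta$ of $\theta_*$ such that
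\[
\int_\Omega X\cdot dJ_t\ge\tfrac12\quad\mbox{and}\quad\gamma(\Theta,t)\cap\bO=\emptyset\qquad\mbox{for }t\in I'.
\]
Let $\psi_0\in C_c^\infty(\Theta)$ have integral $1$. Let $\psi$ be a primitive of $\psi_1-\psi_0$, which is periodic, and set $\phi:=\tilde\chi\,\psi(\theta)$. For $t\in I'$ the field $\nabla\phi-X$ vanishes on $\Gamma_t\cap\bO$. By Proposition \ref{P.prod} it follows that $\int_{I'}\int_\Omega(\nabla\phi-X)\cdot Ju\to0$. Also $\int_{I'}\int_\Omega\nabla\phi\cdot Ju\to0$, because $\calN(s)=0$. Hence $\int_{I'}\int_\Omega X\cdot dJ_t\,dt=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L.ends}]
We take $c_0\le1$ and $\rho_0^2\le t_1-t_*$. In this proof the constants $C$ do not depend on $\rho$, $c_0$ or $\beta$, whereas the terms $o(1)$ may.

\smallskip

{\bf 1}. \emph{Test fields.} We claim that for every $a\in\partial\Omega$ there is a smooth field $Z_a$, supported in $B_{7\rho}(a)$, such that $|\nabla^jZ_a|\le C\rho^{-j}$ for $j=0,1,2$, and
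\begin{equation}\label{Za}
Z_a\cdot\nu\ge{\bf 1}_{B_\rho(a)}\ \mbox{ on }\partial\Omega,
\qquad|\sym\nabla Z_a|\le C\rho^{-1/2}\ \mbox{ on }\Gamma_{t_*}.
\end{equation}

Use orthonormal coordinates $(x',x_3)$ centred at $a$, with third axis $\nu(a)$. Near the wall, the distance to $\partial\Omega$ is a smooth nonnegative function along $\Gamma_{t_*}$, so its derivative is $O(\sqrt\rho)$ wherever its value is $O(\rho)$. In $B_{7\rho}(a)$ this distance equals $-x_3+O(\rho^2)$, and any two points of $\Gamma_{t_*}\cap B_{7\rho}(a)$ are joined by an arc of length $O(\rho)$. Hence there is $h\in[-7\rho,7\rho]$ such that
\[
|x_3-h|\le C\rho^{3/2}\qquad\mbox{on }\Gamma_{t_*}\cap B_{7\rho}(a).
\]

We choose three cutoffs at scale $\rho$, with values in $[0,1]$. The first, $\phi_1(x')$, equals $1$ for $|x'|\le\rho$ and vanishes for $|x'|\ge2\rho$. The second, $\phi_2(x_3)$, equals $1$ for $|x_3|\le\rho$, vanishes for $|x_3|\ge5\rho$, and is constant for $|x_3-h|\le\rho$. (Let it drop between $4\rho$ and $5\rho$ if $|h|\le3\rho$, and between $\rho$ and $2\rho$ otherwise.) The third, $\phi_3$, equals $1$ on $B_{6\rho}(a)$ and is supported in $B_{7\rho}(a)$. Set
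\[
Z_a:=\phi_2\big(\phi_1\nu(a)-(x_3-h)\nabla\phi_1\big)+C'\rho\,\phi_3\,\nu(a).
\]
On the support, $\nu=\nu(a)+O(\rho)$, so the first part of \eqref{Za} holds if $C'$ is large. Where $\phi_2$ is locally constant,
$\sym\nabla Z_a=-\phi_2(x_3-h)\nabla^2\phi_1+O(1)$, with $\phi_2$ standing for that constant. This gives the second part.

\smallskip

{\bf 2}. \emph{The filament exerts little force.} For a Lipschitz function $\phi(x)\ge0$, \eqref{energy} applied to $\phi^2$ gives
\[
\frac d{dt}\Big(\int_\Omega\phi^2e\Big)^{1/2}\le\sqrt2\,\Lip\phi\ \|\partial_tu\|_{L^2}.
\]
Suppose that $\Lip\phi\le C/\rho$. By \eqref{before}, \eqref{D} and the hypothesis on $D$,
\[
\Big(\frac1\ell\int_\Omega\phi^2e(t)\Big)^{1/2}\le\Big(\pi\int_{\Gamma_{t_*}}\phi^2\Big)^{1/2}+C\sqrt{c_0\rho}+o(1)
\]
uniformly for $t\in[t_*,t_*+\rho^2]$. We apply this to a cutoff of $B_{7\rho}(a)$ and to $\phi=\rho|\sym\nabla Z_a|$. The tensor $S$ is symmetric and $|S|\le Ce$. So \eqref{Za} and the Cauchy-Schwarz inequality give, for these $t$ and small $\ep$,
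\begin{equation}\label{small}
\frac1\ell\int_{\Omega\cap B_{7\rho}(a)}e(t)\le C\rho,
\qquad\frac1\ell\Big|\int_\Omega S(t):\nabla Z_a\Big|\le C\big(\sqrt\rho+\sqrt{c_0}\big).
\end{equation}

\smallskip

{\bf 3}. \emph{Following an end.} The ends may move very fast, so we let the test field depend on $\ep$ and on time. Cover $\partial\Omega$ by balls $B_\rho(a_k)$, $k=1,\dots,n$, with $a_k\in\partial\Omega$, and let $(\zeta_k)$ be a subordinate partition of unity. Set
\[
N^k(t):=\sup_\phi\frac1\pi\int_{\partial\Omega}\zeta_k\,\phi\ Ju(t)\cdot\nu,
\]
with $\phi$ as in the definition of the gap. By \eqref{stokes}, $N_\ep\le\sum_kN^k$.

We apply the Jacobian estimate \eqref{JS} below, with $\lambda=2$, to the trace $v$ in a nearly isometric chart of $\partial\Omega\cap B_\rho(a_k)$. If the energy of $v$ there is less than $\ell$, the integer part in \eqref{JS} vanishes and $N^k=o(1)$. Thus for small $\ep$,
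\begin{equation}\label{quantum}
N^k(t)\ge\frac\beta{2n}\quad\Longrightarrow\quad\int_{\partial\Omega\cap B_\rho(a_k)}e(t)\ge\ell .
\end{equation}

Next, the trace inequality and \eqref{apriori} give
\[
\|v(t)-v(t')\|_{L^2}^2\le C\|u(t)-u(t')\|_{L^2}\|u(t)-u(t')\|_{H^1}\le C\ell\,|t-t'|^{1/2}.
\]
If $t$ and $t'$ are good times, an integration by parts on $\partial\Omega$ then yields
\begin{equation}\label{slow}
\begin{aligned}
|N^k(t)-N^k(t')|&\le C_\rho\|v(t)-v(t')\|_{L^2}\big(\|\nabla v(t)\|_{L^2}+\|\nabla v(t')\|_{L^2}\big)\\
&\le C_\rho\,\ell^3|t-t'|^{1/4}.
\end{aligned}
\end{equation}
Let $\mathcal T_k$ be the set of good times at which $N^k>\beta/n$. Define
\[
\tilde\psi_k(t):=\big(1-\ell^{13}\dist(t,\mathcal T_k)\big)_+,\qquad
\psi_k:=\frac{\tilde\psi_k}{\max\{1,\sum_j\tilde\psi_j\}},\qquad p:=\sum_k\psi_k,
\]
with $\tilde\psi_k=0$ if $\mathcal T_k$ is empty. Then $0\le p\le1$, and $p=1$ at every good time at which $N_\ep>\beta$. If $t$ is good and $\psi_k(t)>0$, then \eqref{slow} shows that \eqref{quantum} applies.

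\smallskip

{\bf 4}. \emph{Balance of forces.} We integrate \eqref{stress} over $(t_*,s)$ with the field $Z_\ep:=\sum_k\psi_k(t)Z_{a_k}(x)$. It is bounded by $C$, and $\Lip Z_\ep\le\ell^{14}$ for small $\ep$. By \eqref{Za}, Step 3 and \eqref{bad},
\[
\frac1\ell\int_{t_*}^s\!\int_{\partial\Omega}e\,Z_\ep\cdot\nu\ge\int_{t_*}^sp\,dt-o(1).
\]
We estimate the right-hand side of \eqref{stress} by \eqref{small} and \eqref{force}, using $|\partial_tu|^2\le2|\partial_tu+\partial_Bu|^2+C|\nabla u|^2$. This gives
\[
\int_{t_*}^sp\,dt\le C\Big(\sqrt\rho+\sqrt{c_0}+\sigma\rho+\frac\rho\sigma\Big)\int_{t_*}^sp\,dt+C\sigma\,\Phi(s)+o(1).
\]
We take $\sigma=4C\rho$, and then $c_0$ and $\rho_0$ so small that the coefficient of the integral on the right is at most $\frac12$. Then $\limsup\int_{t_*}^sp\,dt\le C\rho\,\Phi(s)$. Since $p=1$ on $\calG_\ep\cap\{N_\ep>\beta\}$, the lemma follows from \eqref{bad}.
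\end{proof}

\section{Proofs of the Jacobian estimates}\label{S.jac}

The plan is to extend $u$ a little beyond the wall at a negligible cost in energy, and then to use interior estimates. An even reflection will not do, since it creates image vortices. What makes another extension possible is that the trace of a solution has more than the $H^{1/2}$ regularity provided by \eqref{apriori}.

\subsection{Tools}

We recall Theorem 2.1 of Jerrard and Soner \cite{JSo}. For every $\lambda\in(1,2]$ there exist $\omega,C>0$ such that the following holds. Let $O\subset\R^2$ be bounded and open, let $U\in H^1(O,\C)$, and let $\phi$ be Lipschitz with compact support in $O$. Set $\mathsf m:=\logeps^{-1}\int_{\spt\phi}e_\ep(U)$. Then
\begin{equation}\label{JS}
\Big|\int_O\phi\det\nabla U\Big|\le\pi\Big\lfloor\frac{\lambda\mathsf m}\pi\Big\rfloor\|\phi\|_\infty
+C\ep^\omega\|\phi\|_{W^{1,\infty}}(1+\mathsf m)(1+|\spt\phi|).
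\end{equation}
Slicing gives a quantitative form of the product estimate of \cite{SS}.

\begin{lemma}\label{L.slice}
Fix $n\ge2$, $m\ge1$, $\lambda\in(1,2]$ and $a,b\in\R^n$. Let $O$ be an open subset of a fixed ball of $\R^n$. Let $U\in H^1(O,\C)$ and a compactly supported $\phi:O\to[0,1]$ satisfy
\[
\int_O|\nabla U|^2+\ep^{-2}(1-|U|)^2\le\ell^m,\qquad\Lip\phi\le\ell^m .
\]
Then, uniformly in $O$, $U$ and $\phi$,
\[
\Big|\int_O\phi\ i\partial_aU\cdot\partial_bU\Big|\le\frac\lambda{2\ell}\int_O\phi\,\big(|\partial_aU|^2+|\partial_bU|^2\big)+o(1).
\]
\end{lemma}

\begin{proof}
There is nothing to prove if $a$ and $b$ are parallel. Otherwise, after a linear change of variables and an increase of $m$, they are the first two coordinate vectors.

Replacing $U$ by $\hat U:=U/\max\{1,|U|\}$ does not increase any directional derivative. By an integration by parts, it changes the left-hand side by at most $C\ell^m\|U-\hat U\|_{L^2}\|\nabla U\|_{L^2}\le C\ep\ell^{2m}$. So we may assume that $|U|\le1$.

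Let $\eta:=\ell^{-m}$ and $\ep':=\ep\ell^m$. Write $\phi=\sum_{k=0}^{\lfloor1/\eta\rfloor}\phi_k$, where $\phi_k:=\min\{(\phi-k\eta)_+,\eta\}$, and note that $\sum_k\eta\,{\bf 1}_{\spt\phi_k}\le\phi+\eta$. We apply \eqref{JS} to each $\phi_k$ on almost every plane parallel to $a$ and $b$, with the parameters $\ep'$ and $\lambda':=(1+\lambda)/2$. The remainder in \eqref{JS} is affine in the energy, so we may integrate over the planes. Summing over $k$, we bound the left-hand side by
\[
\frac{\lambda'}{|\log\ep'|}\int_O(\phi+\eta)\Big(\frac{|\partial_aU|^2+|\partial_bU|^2}2+\frac{(1-|U|)^2}{\ep'^2}\Big)+C\ep^\omega\ell^C .
\]
The contributions of $\eta$ and of the potential are $O(1/\ell)$, and $\lambda'/|\log\ep'|\le\lambda/\ell$ for small $\ep$.
\end{proof}

In the rest of this section, $d(x)$ is the distance from $x$ to $\partial\Omega$, and $y(x)$ is the nearest point of $\partial\Omega$. We regard \eqref{gp} at a fixed time $t>0$ as an elliptic equation with source $f$.

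\begin{lemma}\label{L.mono}
For $a\in\partial\Omega$ and $r>0$, we have $\int_{\Omega\cap B_r(a)}e(t)\le CrK(t)$.
\end{lemma}

\begin{proof}
It is enough to consider $r$ below a small constant $r_0$. Let
\[
X(x):=x-a-\big((y(x)-a)\cdot\nu(y(x))\big)\,\nu(y(x)).
\]
This field is tangent to the wall, and $X=x-a+O(|x-a|^2)$, $\nabla X=\mathrm{Id}+O(|x-a|)$. Let $E(r)$ denote the energy in $\Omega\cap B_r(a)$. We use \eqref{stress} with $Z$ approaching $X{\bf 1}_{B_r(a)}$. Since $\operatorname{tr}S\ge e$ and $S\le e\,\mathrm{Id}$, we get, for almost every $r$,
\[
(1-Cr)E(r)\le r(1+Cr)E'(r)+Cr\|f\|_{L^2}\sqrt{E(r)} .
\]
So $G:=\sqrt{E(r)/r}$ satisfies $G'\ge-CG-C\|f\|_{L^2}\,r^{-1/2}$. Integrating from $r$ to $r_0$ gives $G(r)\le C(\sqrt\ell+\|f\|_{L^2})$.
\end{proof}

\begin{lemma}\label{L.trace}
Let $\Sigma:=(0,T)\times\partial\Omega$. The trace $v$ satisfies $\|v\|_{H^{5/9}(\Sigma)}^2\le C\ell^4$.
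\end{lemma}

\begin{proof}
{\bf 1}. We first show that, at each time $t>0$ and for all small $r$,
\begin{equation}\label{lap}
\int_{\partial\Omega}\Big(\int_{\Omega\cap B_{2r}(a)}|\Delta u|\Big)^2da\le Cr^3\ell K .
\end{equation}
Let $\eta:=1-|u|^2$, $O:=\Omega\cap B_{4r}(a)$ and $E:=\int_Oe$. Since $|u|\le1+|\eta|$, the equation gives $|\Delta u|\le|f|+\ep^{-2}|\eta|+4e$.

If $r\le\ep$, the Cauchy-Schwarz inequality gives $\int_O\ep^{-2}|\eta|\le C\sqrt{rE}$. If $r>\ep$, we use
\[
-\tfrac12\Delta\eta+\ep^{-2}\eta=|\nabla u|^2+\ep^{-2}\eta^2+u\cdot f,\qquad\partial_\nu\eta=0 .
\]
Let $\chi$ be a cutoff between $B_{2r}(a)$ and $B_{4r}(a)$. We multiply by $\chi\eta/\sqrt{\eta^2+s^2}$, integrate, discard a nonnegative term and let $s\to0$:
\[
\int_O\chi\,\ep^{-2}|\eta|\le4E+\int_O(1+|\eta|)\Big(|f|+\frac Cr|\nabla u|\Big).
\]
Here $\|\eta\|_{L^2(O)}\le2\ep\sqrt E\le2r\sqrt E$. In both cases, therefore,
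\[
\int_{\Omega\cap B_{2r}(a)}|\Delta u|\le C\Big(E+\sqrt{rE}+r^{3/2}\|f\|_{L^2(O)}+r\sqrt E\,\|f\|_{L^2(\Omega)}\Big).
\]
By Lemma \ref{L.mono}, the square of the right-hand side is at most $CrKE+Cr^3\|f\|_{L^2(O)}^2$. By Fubini's theorem, $\int E\,da\le Cr^2\ell$ and $\int\|f\|_{L^2(O)}^2\,da\le Cr^2K$. This proves \eqref{lap}.

\smallskip

{\bf 2}. Next we compare $v$ with an average of $u$ over a flat box. For small $h$ let $r:=h^{2/3}$. Let $k(a,y)\ge0$ be a smooth kernel on $\partial\Omega\times\partial\Omega$, supported in $\{|a-y|\le r\}$, with $\int k(a,y)\,dy=1$ and $k+r|\nabla k|\le Cr^{-2}$. Define
\begin{gather*}
v_r(a):=\int_{\partial\Omega}k(a,y)\,v(y)\,dy,\\
U_h(a):=\int_{\partial\Omega}k(a,y)\,\frac1h\int_0^hu(y-s\nu(y))\,ds\,dy .
\end{gather*}
By Poincar\'e's inequality and \eqref{wall}, $\|v-v_r\|_{L^2}^2\le Cr^2K$.

Let $\psi(x):=k(a,y(x))\,(h-d(x))_+^2/(2h)$. It is supported in a set $Q_a\subset\bO\cap B_{2r}(a)$ of volume at most $Chr^2$. The Neumann condition gives $\int_\Omega\psi\Delta u=-\int_\Omega\nabla\psi\cdot\nabla u$. On $Q_a$ we have
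\[
-\nabla\psi=k\,(1-d/h)\nabla d+O(hr^{-3}),
\]
and the volume element is $(1+O(h))\,ds\,dy$. Moreover,
\[
\int_0^h\Big(1-\frac sh\Big)\frac d{ds}u(y-s\nu)\,ds=\frac1h\int_0^hu(y-s\nu)\,ds-v(y).
\]
It follows that
\[
|U_h-v_r|(a)\le\frac{Ch}{r^2}\int_{Q_a}|\Delta u|+\frac{Ch}{r^3}\int_{Q_a}|\nabla u| .
\]
We square and integrate in $a$, using \eqref{lap} for the first term and the Cauchy-Schwarz inequality for the second. Altogether,
\[
\|v-U_h\|_{L^2(\partial\Omega)}^2\le C\Big(r^2K+\frac{h^2}r\,\ell K+\frac{h^3}{r^2}\,\ell\Big)\le Ch^{4/3}\ell K .
\]

\smallskip

{\bf 3}. Clearly $\|\partial_tU_h\|_{L^2(\partial\Omega)}^2\le Ch^{-1}\|\partial_tu\|_{L^2(\Omega)}^2$. For small $s>0$, we choose $h=s^{6/7}$ and obtain from \eqref{apriori}
\[
\int_0^T\|v(t+s)-v(t)\|_{L^2}^2\,dt\le C\ell^4h^{4/3}+C\ell\,\frac{s^2}h\le C\ell^4s^{8/7}.
\]
By \eqref{wall}, the square of the norm of $v$ in $L^2(0,2T;H^1(\partial\Omega))$ is at most $C\ell^3$. Since $\frac59<\frac47$, these two bounds prove the lemma.
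\end{proof}

\begin{lemma}\label{L.ext}
Let $d_\ep:=\ell^{-216}$ and $\mathcal C:=(0,T)\times\{x\notin\bO:d(x)<d_\ep\}$. There exists $\tilde u\in H^1(\mathcal C)$, with trace $v$ on $\Sigma$, such that
\[
\int_{\mathcal C}|\nabla_{t,x}\tilde u|^2+\ep^{-2}(1-|\tilde u|)^2\le\frac C\ell .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{L.trace}, $v$ is the trace of a function $U$ on an exterior collar of fixed width, with $\|U\|_{H^{19/18}}^2\le C\ell^4$. In dimension four, $H^{1/18}$ embeds in $L^p$ for $\frac12-\frac1p=\frac1{72}$. By H\"older's inequality,
\[
\int_{\mathcal C}|\nabla_{t,x}U|^2\le Cd_\ep^{1/36}\ell^4=C\ell^{-2}.
\]

To control the potential we use the averaging argument of Hardt, Kinderlehrer and Lin \cite{HKL}. For $b\in\C$ with $|b|<\frac12$, let $p_b(z)$ be the point where the ray from $b$ through $z$ meets the unit circle. Set $\Pi_b(z):=\min\{1,|z-b|/\ep\}\,p_b(z)$. Then $|\Pi_b(z)|=1$ for $|z-b|\ge\ep$, and
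\[
|\nabla\Pi_b(z)|\le\frac C{\max\{|z-b|,\ep\}},\qquad|\Pi_b(z)-z|\le C\,\big|1-|z|\big| .
\]
For each $z$, the average over $b$ of $|\nabla\Pi_b(z)|^2$ is at most $C\ell$, and that of $(1-|\Pi_b(z)|)^2$ is at most $C\ep^2$. So for some $b$, the function $U':=\Pi_b\circ U$ satisfies
\[
\int_{\mathcal C}|\nabla_{t,x}U'|^2+\ep^{-2}(1-|U'|)^2\le C\ell^{-1}+Cd_\ep .
\]

Set $\tilde u:=U+\min\{1,d/\ep\}(U'-U)$. The additional terms created in the layer $\{d<\ep\}$ are bounded by a multiple of
\[
\frac1{\ep^2}\int_{\mathcal C\cap\{d<\ep\}}(1-|U|)^2
\le\frac C\ep\int_\Sigma(1-|v|)^2+C\int_{\mathcal C}|\nabla U|^2\le C\ep\ell^3+C\ell^{-2},
\]
where we used \eqref{wall}.
\end{proof}

\subsection{Proof of Proposition \ref{P.prod}}

Since $i\partial_tu\cdot\partial_tu=0$, we have
\[
|i\partial_au\cdot\partial_bu|\le C\big(|\partial_tu||\nabla u|+|\nabla u|^2\big).
\]
By \eqref{apriori}, a time interval of length $2\ell^{-4}$ contributes $O(1/\ell)$ to the left-hand side of \eqref{prod}. After multiplying $\phi$ by a cutoff in time, and increasing $m$, we may thus assume that it vanishes near the ends of $I$, and extend it by zero to other times.

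Extend $u$ to $\mathcal C$ by Lemma \ref{L.ext}, and extend $\phi$ to $\mathcal C$ by $\phi(t,y(x))\,(1-2d(x)/d_\ep)_+$. A fixed partition of unity lifts the situation to $\R^4$, where Lemma \ref{L.slice} applies with a larger $m$. By Lemma \ref{L.ext}, $\mathcal C$ contributes $O(1/\ell)$ to each side. So \eqref{prod} holds with an extra factor $\lambda$ on the right, for every $\lambda\in(1,2]$. The right-hand side is bounded by \eqref{apriori}, and \eqref{prod} follows.

At a good time, we extend $u(t)$ by $v(t,y(x))$ to the exterior collar of width $\ell^{-6}$. This adds $O(1/\ell)$ to the energy, and we conclude in the same way in $\R^3$.\qed

\subsection{Proof of Proposition \ref{P.form}}

By \eqref{prod}, the integral of $i\partial_ju\cdot\partial_ku$ against $\phi\in C^1(I\times\bO)$ is bounded by $C\|\phi\|_\infty+o(1)\|\phi\|_{C^1}$. So any sequence has a subsequence along which
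\[
\ell^{-1}\partial_ju\cdot\partial_ku\to H_{jk},\qquad i\partial_ju\cdot\partial_ku\to H'_{jk},
\]
against $C^0$ and $C^1$ functions respectively, where $H$ and $H'$ are matrices of measures on $I\times\bO$. Moreover $2|H'(a,b)|\le H(a,a)+H(b,b)$ for all $a,b\in\R^4$.

Taking $a$ and $b$ rational, we see that the density of $H+iH'$ with respect to $\operatorname{tr}H$ is almost everywhere a nonnegative Hermitian matrix. It is thus a sum of matrices with entries
\[
\overline{\xi_j}\,\xi_k=\xi_j\cdot\xi_k+i\,(i\xi_j\cdot\xi_k).
\]
Since $q\ge0$, the measure $\sum A_{jk}H_{jk}+A'_{jk}H'_{jk}$ is nonnegative. This is the first assertion. The second follows from the same argument along any convergent sequence of good times.

For \eqref{Nbound}, let $t$ be good and let $\phi$ be as in the definition of the gap. By mollification we find $\phi'$ such that
\[
\|\phi-\phi'\|_\infty\le C\ell^{-6},\qquad\|\nabla\phi'\|_\infty\le C,\qquad\|\nabla^2\phi'\|_\infty\le C\ell^6 .
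\]
By \eqref{stokes}, replacing $\phi$ by $\phi'$ changes $\int_\Omega\nabla\phi\cdot Ju$ by $O(1/\ell)$. By Proposition \ref{P.prod}, $|\int_\Omega\nabla\phi'\cdot Ju|\le C$. At the remaining times $N_\ep\le E_\ep(u)\le C\ell$, and \eqref{bad} completes the proof.\qed

\section{Compactness in time}\label{S.comp}

\begin{proof}[Proof of Proposition \ref{P.comp}]
For $\phi\in C^1(\bO)$, the functions $t\mapsto\ell^{-1}\int_\Omega\phi\,e(t)$ are bounded in $BV([0,T])$, by \eqref{energy} and \eqref{apriori}. Helly's theorem and a diagonal argument over a countable dense set of functions $\phi$ give the measures $\mu_t$ for all $t$.

Lemma \ref{L.slice}, applied in $\Omega$ at a fixed time, gives \eqref{Jbound}. Taking $a$ and $b$ orthonormal, it also shows that every limit point $J$ of $Ju(t)/\pi$ is a measure with $|J|\le\mu_t$. It is divergence free, since $Ju$ is. By \cite{JSo} (see also \cite{ABO}), every limit of $Ju/\pi$ under the bound $E_\ep(u)\le C\ell$ is an integer multiplicity rectifiable current.

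Let $s<t$ and $X\in C_c^\infty(\Omega,\R^3)$. We integrate \eqref{vort} and estimate the result as in \eqref{force}, with $\sigma=\sqrt{t-s}$. By \eqref{apriori},
\[
\limsup_{\ep\to0}\Big|\int_\Omega X\cdot\big(Ju(t)-Ju(s)\big)\Big|\le C\|\nabla X\|_\infty\sqrt{t-s}.
\]
By \eqref{Jbound} we can extract a subsequence along which $Ju(t)$ converges for all rational $t$. The last inequality extends the convergence to every $t\in[0,T]$, and yields \eqref{holder}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABO} G. Alberti, S. Baldo and G. Orlandi, \emph{Variational convergence for functionals of Ginzburg-Landau type}, Indiana Univ. Math. J. 54 (2005), 1411--1472.

\bibitem{BOS05} F. Bethuel, G. Orlandi and D. Smets, \emph{Collisions and phase-vortex interactions in dissipative Ginzburg-Landau dynamics}, Duke Math. J. 130 (2005), 523--614.

\bibitem{BOS06} F. Bethuel, G. Orlandi and D. Smets, \emph{Convergence of the parabolic Ginzburg-Landau equation to motion by mean curvature}, Ann. of Math. 163 (2006), 37--163.

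\bibitem{BPSL} G.P. Bewley, M.S. Paoletti, K.R. Sreenivasan and D.P. Lathrop, \emph{Characterization of reconnecting vortices in superfluid helium}, Proc. Natl. Acad. Sci. USA 105 (2008), 13707--13710.

\bibitem{Ch} D. Chiron, \emph{Boundary problems for the Ginzburg-Landau equation}, Commun. Contemp. Math. 7 (2005), 597--648.

\bibitem{DJMW} M. del Pino, R. Juneman, M. Musso and J. Wei, \emph{On the vortex filament conjecture for the Gross-Pitaevskii equation}, arXiv:2609.13078.

\bibitem{EP} A. Enciso and D. Peralta-Salas, \emph{Approximation theorems for the Schr\"odinger equation and quantum vortex reconnection}, Comm. Math. Phys. 387 (2021), 1111--1149.

\bibitem{Fe} R.P. Feynman, \emph{Application of quantum mechanics to liquid helium}, Progress in Low Temperature Physics 1 (1955), 17--53.

\bibitem{FLS} J. Fischer, T. Laux and T.M. Simon, \emph{Convergence rates of the Allen-Cahn equation to mean curvature flow: a short proof based on relative entropies}, SIAM J. Math. Anal. 52 (2020), 6222--6233.

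\bibitem{HKL} R. Hardt, D. Kinderlehrer and F.-H. Lin, \emph{Existence and partial regularity of static liquid crystal configurations}, Comm. Math. Phys. 105 (1986), 547--570.

\bibitem{Je} R.L. Jerrard, \emph{Vortex filament dynamics for Gross-Pitaevsky type equations}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 1 (2002), 733--768.

\bibitem{JS15} R.L. Jerrard and D. Smets, \emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc. 17 (2015), 1487--1515.

\bibitem{JS21} R.L. Jerrard and D. Smets, \emph{Dynamics of nearly parallel vortex filaments for the Gross-Pitaevskii equation}, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 127.

\bibitem{JSo} R.L. Jerrard and H.M. Soner, \emph{The Jacobian and the Ginzburg-Landau energy}, Calc. Var. Partial Differential Equations 14 (2002), 151--191.

\bibitem{KL} J. Koplik and H. Levine, \emph{Vortex reconnection in superfluid helium}, Phys. Rev. Lett. 71 (1993), 1375--1378.

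\bibitem{KMMS} M. Kurzke, C. Melcher, R. Moser and D. Spirn, \emph{Dynamics for Ginzburg-Landau vortices under a mixed flow}, Indiana Univ. Math. J. 58 (2009), 2597--2621.

\bibitem{Mi} E. Miot, \emph{Dynamics of vortices for the complex Ginzburg-Landau equation}, Anal. PDE 2 (2009), 159--186.

\bibitem{MT} M. Mizuno and Y. Tonegawa, \emph{Convergence of the Allen-Cahn equation with Neumann boundary conditions}, SIAM J. Math. Anal. 47 (2015), 1906--1932.

\bibitem{Pi} L.P. Pitaevskii, \emph{Phenomenological theory of superfluidity near the $\lambda$ point}, Soviet Phys. JETP 8 (1959), 282--287.

\bibitem{SS} E. Sandier and S. Serfaty, \emph{A product-estimate for Ginzburg-Landau and corollaries}, J. Funct. Anal. 211 (2004), 219--244.

\bibitem{Sch} K.W. Schwarz, \emph{Three-dimensional vortex dynamics in superfluid ${}^4$He: line-line and line-boundary interactions}, Phys. Rev. B 31 (1985), 5782--5804.

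\bibitem{Se} S. Serfaty, \emph{Vortex collisions and energy-dissipation rates in the Ginzburg-Landau heat flow, I and II}, J. Eur. Math. Soc. 9 (2007), 177--217 and 383--426.

\bibitem{VPK} A. Villois, D. Proment and G. Krstulovic, \emph{(Non)-universality of vortex reconnections in superfluids}, arXiv:1612.00386.

\end{thebibliography}

\end{document}
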